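\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prb}{\mathbb P}
\newcommand{\cc}{\leftrightarrow}
\newcommand{\U}{\mathcal U}
\newcommand{\Bad}{\mathsf{Bad}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Piv}{Piv}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\negl}{neg}

\title{Percolation of the Single Random Current\\ and of Loop Representations of Potts Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the loop $\mathrm O(1)$ model and the sourceless single random current on $\Z^d$, $d\ge3$, percolate in the entire ordered phase of the Ising model. This answers a question of Duminil-Copin. Edge weights larger than one are also treated, so that in every dimension $d\ge2$ the loop $\mathrm O(1)$ model percolates exactly when $x>\tanh\beta_c$. For the $q$-flow representation of the Potts model, the polynomial lower bound that Hansen, Jiang and Klausen derived from their general coupling is upgraded to percolation. This is unconditional when $q=2$, $d=2$ or $x\ge1$. In the remaining cases it requires slab percolation and weak mixing of the random-cluster model.
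\end{abstract}

\section{Introduction}
The graphical representations of the Ising model form a chain. Adding independent edges to the loop $\mathrm O(1)$ model gives the single random current, and adding more gives the random-cluster model \cite{GJ,LW}. Hansen, Jiang and Klausen \cite{HJK} derived such relations from one general coupling, which also covers the loop-cluster coupling of \cite{ZMED} between the random-cluster model and the $q$-flow model. As an application, they proved that in the ordered phase, the $q$-flow model on a torus of period $2n$ connects the origin to distance $n-1$ with probability at least $cn^{1-d}$ \cite[Theorem D.1]{HJK}. Such a bound does not decide whether the sparser members of the chain have infinite clusters. We show that they do.

Write $\ell_x$ for the loop $\mathrm O(1)$ model on $\Z^d$ with edge weight $x$, $\mathbf P^\emptyset_\beta$ for the traced sourceless single random current, and $\beta_c$ for the critical inverse temperature of the Ising model. Definitions are given in Section \ref{sec:model}.

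\begin{theorem}\label{thm:ising}
Let $d\ge2$.
\begin{enumerate}
\item[(a)] For $x\in(0,\infty)$, we have $\ell_x[0\cc\infty]>0$ if and only if $x>\tanh\beta_c$.
\item[(b)] For $\beta\in(0,\infty)$, we have $\mathbf P^\emptyset_\beta[0\cc\infty]>0$ if and only if $\beta>\beta_c$.
\end{enumerate}
\end{theorem}

Part (b) answers \cite[Question 1]{DC16}, and the theorem settles the first two questions of \cite[Section 5.1]{HJK}. For $d\ge3$, the closest earlier result is due to Hansen, Kj\ae r and Klausen \cite{HKK}. They proved percolation for $x$ close to $1$, and a polynomial lower bound on connection probabilities for $\tanh\beta_c<x\le1$. More recently, uniqueness and mixing of both measures were proved in \cite{HK}, and supercritical sharpness of the \emph{double} current in \cite{GPPS}. For $d=2$, part (a) is due to Garet, Marchand and Marcovici \cite{GMM}, except at $x=1+\sqrt2$, where they conjectured it.

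Our argument works for the $q$-flow model $\ell^q_x$, of which $\ell_x$ is the case $q=2$. For $x\in(0,1]$, define $p$ by
\[
x=\frac{p}{p+q(1-p)},
\]
and let $x_c$ correspond to the critical point $p_c$ of the random-cluster model. For $q=2$, we have $x_c=\tanh\beta_c$. Let $\phi^0_G$ and $\phi^1_G$ be the free and wired random-cluster measures with parameters $(p,q)$, and let $\Lambda_n=[-n,n]^d\cap\Z^d$. We use two standard conditions.
\begin{enumerate}
\item[(S)] There is an $L_0$ such that the slabs $S_n=([-n,n]^2\times[-L_0,L_0]^{d-2})\cap\Z^d$ satisfy $\inf_n\min_{y\in S_n}\phi^0_{S_n}[0\cc y]>0$.
\item[(M)] For an edge $e$ at the origin, $\phi^1_{\Lambda_n}[\omega_e]-\phi^0_{\Lambda_n}[\omega_e]$ decays faster than any power of $n$.
\end{enumerate}
For $q=2$ and $d\ge3$, both hold for all $p>p_c$. Condition (S) is Bodineau's theorem \cite{Bod}, and (M) is due to Duminil-Copin, Goswami and Raoufi \cite[Proposition 1.5]{DGR}.

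\begin{theorem}\label{thm:flow}
Let $d,q\ge2$ be integers with $(d,q)\ne(2,2)$, and let $x\in(x_c,1)$. If both $d\ge3$ and $q\ge3$, assume \textup{(S)} and \textup{(M)}. Then $\ell^q_x$ almost surely has exactly one infinite cluster. Moreover, if $G_n$ is any finite graph extending\footnote{That is, $G_n$ contains the box as a subgraph, and its other edges meet the box only at boundary vertices.} $\Lambda_{n+\lceil\sqrt n\rceil}$, such as a large enough torus, then
\[
\lim_{n\to\infty}\ell^q_{G_n,x}[0\cc\partial\Lambda_n]=\ell^q_x[0\cc\infty]>0 .
\]
\end{theorem}

\begin{remark}
For $q\ge3$ and $x\ge1$, percolation holds in all dimensions $d\geq2$ without assumptions (Proposition \ref{prop:large}). For $q\ge3$, $d\ge3$ and $x\in(x_c,1)$, conditions (S) and (M) are expected to hold, but we do not prove them. In that range our answer to the third question of \cite[Section 5.1]{HJK} is conditional, whereas the polynomial bound of \cite{HJK} is not.
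\end{remark}

The flow models are neither monotone nor positively associated, so the proof introduces a monotone parameter of its own. We rewire the flow $\eta$ inside unit cubes to obtain flows $\eta^s$ whose clusters grow with $s$, with $\eta^1=\eta$. The topological argument behind the polynomial lower bound applies to every $\eta^s$, so none of them has exponential decay. It therefore suffices to show that the transition in $s$ is sharp.

For this, we write $\eta$ as a function of independent variables and use the OSSS inequality \cite{OSSS}, following \cite{DRT,DRTV}. The influences in that inequality must be compared with the derivative in $s$. Such comparisons go back to Aizenman and Grimmett \cite{AG}, and versions with unbounded range appear in \cite{DGRS,HS}. Here, one variable can change the flow across a whole cluster of ``bad'' blocks. The main new step, Proposition \ref{prop:influence}, concerns the two open clusters that such a change would join. Either many of the bad blocks are close to both clusters, and there are proportionally many local pivotals. Or many are far from one cluster, and then the bad blocks remain unlikely after conditioning on that cluster.

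Section \ref{sec:model} recalls the coupling and states the mixing and coding properties that we need. The interpolation is introduced in Section \ref{sec:rewire}, and Theorem \ref{thm:flow} is proved in Section \ref{sec:sharp}. Section \ref{sec:large} treats $x\ge1$ and completes the proof of Theorem \ref{thm:ising}. Section \ref{sec:open} lists open questions. The proofs of the propositions of Section \ref{sec:model} are in the appendices.

\section{The flow model and the loop-cluster coupling}\label{sec:model}
A \emph{chain} on a graph $G$ is an antisymmetric function $\eta$ from oriented edges to $\Z/q\Z$. Its divergence $\partial\eta$ gives the total inflow at each vertex, and $\eta$ is a \emph{flow} if $\partial\eta=0$. An edge is open if it belongs to $\supp\eta$. Note that the restriction of a flow to one of its clusters is a flow. For finite $G$, the $q$-flow measure is the measure on flows given by $\ell^q_{G,x}[\eta]\propto x^{|\supp\eta|}$. A random flow on $\Z^d$ is \emph{Gibbs} if, given its values outside any finite edge set, the possible completions have these weights.

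Let $\Prb_x$ denote Bernoulli percolation, with $x\le1$, and let $a$ be the divergence of some chain on $G$. The loop-cluster coupling with sources $a$ is
\begin{equation}\label{eq:coupling}
\mathcal P[\omega,\eta]\propto\Prb_x[\omega]\,\mathbf 1[\supp\eta\subset\omega,\ \partial\eta=a].
\end{equation}
Let $\mathcal F_a$ be the increasing event that $a$ sums to zero on every cluster of $\omega$. The number of chains compatible with $\omega$ is $\mathbf 1_{\mathcal F_a}q^{|\omega|+\kappa(\omega)-|V(G)|}$, where $\kappa$ counts clusters. Hence, by \cite[Theorem 1.1]{HJK}, $\omega$ has law $\phi^0_G[\,\cdot\mid\mathcal F_a]$ and $\eta$ has weights $x^{|\supp\eta|}$. Given $\omega$, the chain $\eta$ is uniform among the compatible ones. Given $\eta$, the configuration $\omega$ is the union of $\supp\eta$ with an independent sample of $\Prb_x$.

Take $a=0$ and $G=\Lambda_N$. The measures $\phi^0_{\Lambda_N}$ increase to a limit $\phi$. In an increasing coupling, the group of restrictions of flows to a fixed finite edge set stabilizes. Thus \eqref{eq:coupling} converges to a coupling of $\omega\sim\phi$ with a flow $\eta$, whose law we call $\ell^q_x$. It has the following properties.
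\begin{enumerate}
\item[(C1)] Given $\omega$, the restriction of $\eta$ to any finite edge set is uniform among the restrictions of finitely supported flows on $\omega$.
\item[(C2)] Given $\eta$, the configuration $\omega$ is the union of $\supp\eta$ with an independent sample of $\Prb_x$.
\end{enumerate}
The measure $\ell^q_x$ is Gibbs and invariant under the automorphisms of $\Z^d$. For $q=2$ and $x>1$, we follow \cite[Section 5.1]{HJK} and let $\ell_x$ be the law of the complement of a sample of $\ell_{1/x}$. It is Gibbs for the weight $x$. Finally, with $\cup$ denoting the union of independent samples,
\begin{equation}\label{eq:current}
\mathbf P^\emptyset_\beta=\ell_x\cup\Prb_{1-\sqrt{1-x^2}},\qquad x=\tanh\beta ,
\end{equation}
see \cite[Section 2]{HJK}.

\paragraph{Notation.}
Except in Sections \ref{sec:large} and \ref{sec:open}, we fix $d,q,x$ as in Theorem \ref{thm:flow} and write $\ell=\ell^q_x$. Positive constants $c,C$ may depend on $d,q,x$ and change from line to line. We write $\negl(m)$ for a quantity decaying faster than any power of $m$. Distances are in the supremum norm, and $\Lambda_n(y)=y+\Lambda_n$. Boxes are identified with their induced subgraphs, and $\partial\Lambda_n=\Lambda_n\setminus\Lambda_{n-1}$.

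\subsection{Unique crossings and mixing}
For $1\le m<n$, let $\U(m,n)$ be the event that at most one cluster of $\omega$ restricted to $E(\Lambda_n)\setminus E(\Lambda_m)$ meets both $\Lambda_m$ and $\partial\Lambda_n$.

\begin{proposition}\label{prop:unique}
For $1\le m<n\le N$ and every non-empty increasing event $\mathcal F$,
\[
\phi^0_{\Lambda_N}[\U(m,n)^c\mid\mathcal F]\le Cn^{2d}e^{-c(n-m)}.
\]
Furthermore, $\phi[\Lambda_n\not\cc\infty]\le Ce^{-cn}$.
\end{proposition}

\begin{proposition}\label{prop:mixing}
Consider the flow model on $\Lambda_{n+m}$ with any admissible sources on $\partial\Lambda_{n+m}$. Its marginal on $\Lambda_n$ is within total variation distance $(n+m)^{2d}\negl(m)$ of that of $\ell$.
\end{proposition}

These are variants of results of Hansen and Klausen \cite[Theorems 1.1 and 3.1]{HK}, which build on \cite{Pis}. We need them for thin annuli, so proofs are included in Appendix \ref{app:mixing}.

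Call $y\in\Z^d$ \emph{$L$-regular} for $\omega$ if $\Lambda_L(Ly)\cc\partial\Lambda_{5L}(Ly)$ and the translate of $\U(2L,4L)$ by $Ly$ occurs. Under $\phi$, this fails with probability $\negl(L)$. For regular $y$, choose a \emph{hub} $h_y\in\Lambda_L(Ly)$ connected to $\partial\Lambda_{5L}(Ly)$. Every vertex of $\Lambda_{2L}(Ly)$ that is connected to $\partial\Lambda_{4L}(Ly)$ is then connected to $h_y$ inside $\Lambda_{4L}(Ly)$. This applies in particular to the hub of a regular neighbour of $y$.

\subsection{Coding by independent variables}
Elements of $\Z^d\times\mathbb N_0$ are called \emph{sites}. Given a set $\Bad$ of sites, say that $v$ is \emph{linked} to $w$ if there is a sequence of sites from $v$ to $w$, with steps of length at most $30$, all of whose intermediate sites are bad.

\begin{proposition}\label{prop:coding}
For every $\varepsilon>0$ there are an integer $L$, independent variables $Z=(Z_v)$ indexed by sites, and a flow $\eta\sim\ell$ and a set of sites $\Bad$, both functions of $Z$, with the following properties.
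\begin{enumerate}
\item[(a)] For each $y\in\Z^d$, there is an algorithm which almost surely computes $\eta$ on $\Lambda_{2L}(Ly)$ after reading finitely many variables. It reads $Z_v$ only if $v$ is linked to $(y,0)$.
\item[(b)] Let $D$ be a finite set of sites, and let $E$ be a set of edges containing no edge of $\Lambda_{24L}(Ly)$ for any $(y,0)\in D$. Then, almost surely,
\[
\Prb\big[D\subset\Bad\ \big|\ \eta|_E\big]\le\varepsilon^{|D|}.
\]
\end{enumerate}
\end{proposition}

The construction is given in Appendix \ref{app:coding}. It combines coupling from the past for the random-cluster model, as in Harel and Spinka \cite{HaS}, with sampling from generating sets of cycles, as in Angel, Ray and Spinka \cite{ARS}. The additional point is that (b) holds conditionally on the output.

\section{Interpolation by local rewiring}\label{sec:rewire}
A \emph{cell} is a unit cube $y+\{0,1\}^d$ such that the coordinates of $y$ are all even or all odd. Every edge belongs to exactly one cell. The family of cells is preserved by permutations of the coordinates and by reflections in the hyperplanes $\{y_i=k+\frac12\}$, $k\in\Z$. The group $\Gamma$ generated by these maps acts transitively on $\Z^d$ and contains the translations by $2\Z^d$. For $d=2$, this is the checkerboard decomposition used in \cite{GMM}.

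A cube is \emph{full} for a chain if the open edges of the cube connect all its vertices.

\begin{lemma}\label{lem:fill}
Every chain on a cell can be made full by adding a flow supported in that cell.
\end{lemma}

For $q=2$, this says that the cube is collapsible in the sense of Catlin \cite{Cat}. It is the only place where $(d,q)\ne(2,2)$ is needed.

\begin{proof}
Making a face full, by adding a flow on that face, can only merge clusters. We may therefore treat the faces one at a time. It suffices to handle a square if $q\ge3$, and a three-dimensional cube if $q=2$.

On a square, add each of the $q$ constant circulations in turn. Each edge vanishes for exactly one of them. Since $q\ge3$, some choice leaves at most one edge closed.

On a three-dimensional cube, let $M$ consist of two parallel edges of the top face and the two edges of the bottom face in the other direction. The remaining edges form a Hamiltonian cycle $H$. By adding cycles that use one edge of $M$ and otherwise follow $H$, we may assume that $M$ is open. Contracting $M$ leaves four vertices, any two of which are joined by an edge of $H$. Adding $H$ exchanges its open and closed edges. Since a graph or its complement is connected, one of the two choices is full.
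\end{proof}

Let $\eta\sim\ell$. Independently for each cell $Q$, let $\zeta_Q$ be a uniform flow on $Q$ and let $\tau_Q$ be uniform on $[0,1]$. Put $X_Q=(\eta|_Q,\zeta_Q,\tau_Q)$, and define the flow
\[
\eta^s=\eta+\sum_{Q\text{ full for }\eta,\ \tau_Q>s}\zeta_Q,\qquad s\in[0,1].
\]
Thus, a full cell is either left intact or rewired at random. The vertex sets of the clusters of $\eta^s$ increase with $s$, and $\eta^1=\eta$. The law of $\eta^s$ is $\Gamma$-invariant. Set
\[
\theta_n(s)=\Prb[0\cc\partial\Lambda_n\text{ in }\eta^s],\qquad\theta_0(s)=1.
\]
From now on $s\in[\frac14,\frac34]$, and all constants are uniform in $s$ and $n$.

\subsection{A polynomial lower bound}
The next lemma adapts the winding argument of \cite{HKK,HJK}, see also \cite{CGHP}. The point is that rewiring does not affect windings.

\begin{lemma}\label{lem:poly}
For all $n\ge1$, we have $\theta_n(s)\ge cn^{-d}$.
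\end{lemma}

\begin{proof}
We may assume that $n$ is large. For a finitely supported flow $\alpha$, let
\[
W(\alpha)=\sum_{y:\ y_1>0,\ y_2=0}\alpha(y,y+\mathbf e_2).
\]
Call a vertex $u$ \emph{far} if $\max(|u_1|,|u_2|)\ge5n$. If $u$ is far and $\alpha$ is supported in $\Lambda_{4n}(u)$, then $W(\alpha)=0$. Indeed, either no edge of the box contributes, or $W(\alpha)$ is the total flux through a hyperplane.

Couple $\eta$ with $\omega\sim\phi$. With probability at least $\frac12$, all $80$ lattice points $y$ on the boundary of the square $[-10,10]^2\times\{0\}^{d-2}$ are $n$-regular. On this event, join consecutive hubs by open paths inside the boxes $\Lambda_{4n}(ny)$, going counterclockwise. This defines a flow $\gamma=\gamma(\omega)$ on $\omega$. It differs from the unit circulation around $[-10n,10n]^2\times\{0\}^{d-2}$ by flows supported in these boxes, so $W(\gamma)=1$. Off the event, set $\gamma=0$.

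By (C1), $\tilde\eta=\eta+\gamma$ has law $\ell$. Construct $\tilde\eta^s$ from $\tilde\eta$ using the same $\zeta_Q$ and $\tau_Q$. Suppose that $\gamma\ne0$, and let $H\subset\Lambda_{15n}$ be the set of vertices of cells meeting $\gamma$. All of them are far. The difference $\tilde\eta^s-\eta^s$ is $\gamma$ plus flows on these cells, so $W(\tilde\eta^s-\eta^s)=1$.

The two flows differ only on edges with both ends in $H$. Hence the set of vertices connected to $H$ is the same in both. Restrict both flows to this set, which does not change their difference. If no $u\in H$ were connected to $\partial\Lambda_n(u)$ in either flow, each restriction would be a finite sum of flows with $W=0$, a contradiction. Thus $\frac12\le2|\Lambda_{15n}|\theta_n(s)$.
\end{proof}

\subsection{Pivotal cells}
Fix $n$ and $s$, and let $f=\mathbf 1[0\cc\partial\Lambda_n\text{ in }\eta^s]$. Let $K$ and $K'$ be the sets of vertices connected in $\eta^s$ to $0$ and to $\Z^d\setminus\Lambda_{n-1}$, respectively. For a vertex set $\Delta$, define
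\[
\Piv(\Delta)=\{f=0,\ K\cap\Delta\ne\emptyset,\ K'\cap\Delta\ne\emptyset\},\qquad\Pi=\sum_{Q}\Prb[\Piv(Q)],
\]
where the sum is over cells. For a finite family $\mathcal G$ of cells, let $\Piv^*(\mathcal G)$ be the event that $f=0$, but that opening all edges of the cells of $\mathcal G$ would connect $0$ to $\partial\Lambda_n$.

\begin{lemma}\label{lem:surgery}
We have $\theta_n'(s)\ge c\,\Pi$. Moreover, for every finite family $\mathcal G$ of cells,
\[
\Prb[\Piv^*(\mathcal G)]\le C^{|\mathcal G|}\sum_{Q\in\mathcal G}\Prb[\Piv(Q)].
\]
\end{lemma}

\begin{proof}
Condition on $(X_{Q'})_{Q'\ne Q}$. Both $\eta|_Q$ and $\eta^s|_Q$ then lie in a known coset of the group of flows on $Q$. By the Gibbs property, $\eta|_Q$ takes each value in this coset with probability at least $c$. By Lemma \ref{lem:fill}, one of these values is full.

If $\Piv(Q)$ has positive conditional probability, there is a value $\alpha$ in the coset such that $\eta^s|_Q=\alpha$ implies $\Piv(Q)$. With conditional probability at least $c$, the cell is full for $\eta$, $\tau_Q>s$ and $\zeta_Q=\alpha-\eta|_Q$. On this event, the bit $\mathbf 1[\tau_Q\le s]$ is pivotal for $f$. Russo's formula, applied given $\eta$ and $(\zeta_Q)$, proves the first claim.

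For the second, list $\mathcal G$ as $Q_1,\dots,Q_k$. Let $\mathcal E_i$ be the event that opening $Q_1,\dots,Q_i$ would connect $0$ to $\partial\Lambda_n$, while opening $Q_1,\dots,Q_{i-1}$ would not. These events cover $\Piv^*(\mathcal G)$, and $\mathcal E_i$ does not involve $X_{Q_1},\dots,X_{Q_{i-1}}$. By successive conditioning, given $\mathcal E_i$, the probability that every $Q_j$ with $j<i$ is full for $\eta$ and has $\tau_{Q_j}\le s$ is at least $c^{i-1}$. In that case $\Piv(Q_i)$ occurs. Summing over $i$ finishes the proof.
\end{proof}

\section{Sharpness along the interpolation}\label{sec:sharp}
\subsection{Bridging at subexponential cost}
We first turn a pivotal box into a pivotal cell, at a cost which is subexponential in the radius. The idea of bridging with many separated crossings and closing the gaps by hand is taken from \cite{DGRS}.

\begin{lemma}\label{lem:bridge}
For every $\mu>0$ there is a $C_\mu$ such that every box $\Delta=\Lambda_R(w)$ satisfies
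\[
\Prb[\Piv(\Delta)]\le C_\mu e^{\mu R}\sum_{Q\cap\Delta\ne\emptyset}\Prb[\Piv(Q)].
\]
\end{lemma}

\begin{proof}
Let $r$ be a large integer, chosen at the end. The constants $C$ below do not depend on $r$. For $R<20r$, apply Lemma \ref{lem:surgery} to the cells meeting $\Delta$. Assume from now on that $R\ge20r$.

\emph{Step 1: one crossing.} Consider triples $(F,a,b)$, where $F$ is a translate of $\Lambda_r$ and $a,b$ lie on opposite faces of $F$. A triple \emph{succeeds} if $a\cc b$ in $\eta^s$ inside $F$. A path from $0$ to $\partial\Lambda_{2r}$ has a minimal subpath of diameter $2r$, and this subpath makes some triple succeed. By Lemma \ref{lem:poly} and a union bound, some triple succeeds with probability at least $r^{-C}$. We call its images under $\Gamma$ \emph{crossings}.

Let $F^+$ be the box concentric with $F$ of radius $r+1+\lceil\sqrt r\rceil$. Success depends only on the $X_Q$ for cells meeting $F$. By Proposition \ref{prop:mixing}, for large $r$,
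\begin{equation}\label{eq:cross}
\Prb\big[(F,a,b)\text{ succeeds}\ \big|\ X_Q:\ Q\text{ has no edge in }F^+\big]\ge r^{-C}.
\end{equation}

\emph{Step 2: a sequence of crossings.} For all $u,z\in\Delta$, we fix crossings $(F_i,a_i,b_i)_{1\le i\le M}$, with $M\le CR/r$, such that the $F_i^+$ are disjoint subsets of $\Lambda_{R-1}(w)$ and, with $b_0=u$ and $a_{M+1}=z$,
\begin{equation}\label{eq:gaps}
\sum_{i=1}^{M+1}|a_i-b_{i-1}|\le C\big(r+R/\sqrt r\big).
\end{equation}
To construct them, reflect a crossing in the half-integer hyperplane lying $\frac32$ beyond $F^+$ on the side of $b$, and exchange the names of the two marked points of the image. Repeating this gives a straight row of crossings, with disjoint enlarged boxes and gaps at most $C\sqrt r$. Using $\Gamma$, such a row can be centred within distance $2$ of any axis-parallel segment.

Now move $u$ and $z$ by at most $10r$ into $\Lambda_{R-10r}(w)$. Join the resulting points by at most $d$ segments, changing one coordinate at a time. Discard a length $10r$ from both ends of each segment. The remaining pieces are at mutual distance at least $10r$, and we lay a row along each of them.

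\emph{Step 3: building the bridge.} The event $\Piv(\Delta)$ is the disjoint union of the events
\[
\mathcal E_A=\{K'=A,\ K\cap\Delta\ne\emptyset\},\qquad 0\notin A,\quad A\cap\Delta\ne\emptyset .
\]
Fix $A$, and condition on the $X_Q$ for all cells which meet $A$ or are not contained in $\Delta$. This determines $\mathcal E_A$. On $\mathcal E_A$, it also determines a vertex $u\in\Delta$ joined to $0$ without using edges of $\Delta$, where $u=0$ if $0\in\Delta$. Choose $z\in A\cap\Delta$ and take the crossings from Step 2.

Let $I$ be the first index such that $F_I^+$ is within distance $1$ of a point $z'\in A$. Then $z'\in\Delta$. If there is no such index, let $I=M+1$ and $z'=z$. For $i<I$, no conditioned cell has an edge in $F_i^+$. By \eqref{eq:cross}, all crossings with $i<I$ succeed with conditional probability at least $r^{-CM}$.

Fix shortest lattice paths from $b_{i-1}$ to $a_i$ for $i<I$, and from $b_{I-1}$ to $z'$. Let $\mathcal G$ be the family of cells containing their edges. If the crossings succeed, then $\Piv^*(\mathcal G)$ occurs. The cells of $\mathcal G$ meet $\Delta$, and $|\mathcal G|\le C(r+R/\sqrt r)$ by \eqref{eq:gaps}. Since $\mathcal G$ is determined by $(u,z,I,z')$, it takes at most $R^C$ values. Summing over $A$ and using Lemma \ref{lem:surgery}, we get
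\[
\Prb[\Piv(\Delta)]\le r^{CR/r}\,R^C\,C^{\,r+R/\sqrt r}\sum_{Q\cap\Delta\ne\emptyset}\Prb[\Piv(Q)].
\]
The lemma follows by taking $r$ large in terms of $\mu$.
\end{proof}

\subsection{From influences to pivotal cells}
Choose $C_0=C_0(d)$ such that at most $C_0^k$ sets of $k$ sites contain a given site and are connected by steps of length at most $30$. Fix $\varepsilon$ with $eC_0\varepsilon^{1/3}\le\frac12$, and realize $\eta$ as in Proposition \ref{prop:coding}. Constants may now depend on the corresponding $L$.

Let $B_y=Ly+\{0,\dots,L-1\}^d$. Append to $Z_{(y,0)}$ the variables $(\zeta_Q,\tau_Q)$ of the cells whose lowest corner lies in $B_y$. Then $\eta^s$ can be computed on all edges touching $B_y$ by reading only variables at sites linked to $(y,0)$. The appended variables are independent of $(\eta,\Bad)$, so we may also condition on them in Proposition \ref{prop:coding}(b).

Let $Z^v$ be $Z$ with the coordinate $Z_v$ resampled independently, and put $\Inf_v=\Prb[f(Z)\ne f(Z^v)]$.

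\begin{proposition}\label{prop:influence}
We have $\sum_v\Inf_v\le C\,\Pi$.
\end{proposition}

\begin{proof}
By symmetry, $\Inf_v=2\Prb[\mathcal J_v]$, where $\mathcal J_v=\{f(Z)=0,\ f(Z^v)=1\}$. Below, $K$, $K'$ and $\Bad$ refer to $Z$.

Let $D_v$ consist of $v$ and all sites that can be reached from $v$ by steps of length at most $30$ landing on bad sites. Write $v=(z,j)$ and $k=|D_v|$, and set $\Delta_{z,k}=\Lambda_{60Lk}(Lz)$. If $v$ is linked to $(y,0)$, then $|v-(y,0)|\le30k$. Hence resampling $Z_v$ changes $\eta^s$ only inside $\Delta_{z,k}$, and only if $j\le30k$. Therefore,
\begin{equation}\label{eq:J}
\text{on }\mathcal J_v\cap\{|D_v|=k\},\text{ we have }j\le30k\text{ and }\Piv(\Delta_{z,k})\text{ occurs}.
\end{equation}

Say that a site is \emph{near} a vertex set $A$ if it has the form $(y,0)$ and $\Lambda_{25L}(Ly)$ meets $A$. A site near both $K$ and $K'$ is a \emph{contact}. At least one of the following holds:
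\begin{enumerate}
\item[(i)] at least $k/3$ sites of $D_v$ are contacts;
\item[(ii)] at least $k/3$ sites of $D_v$ are not near $K'$;
\item[(iii)] at least $k/3$ sites of $D_v$ are not near $K$.
\end{enumerate}

\emph{Case (i).} In any configuration, the number of sites $v$ satisfying (i) is at most
\[
\sum_{w\text{ contact}}\ \sum_{v:\,w\in D_v}\frac{3}{|D_v|}.
\]
If $w\in D_v$, then $D_w\subset D_v$ and $v$ is within distance $30$ of $D_w$. So the inner sum is at most $3\cdot61^{d+1}$. When $f=0$, the site $(y,0)$ is a contact exactly if $\Piv(\Lambda_{25L}(Ly))$ occurs. By Lemma \ref{lem:surgery},
\[
\sum_v\Prb[\mathcal J_v,\text{(i)}]\le C\sum_y\Prb[\Piv(\Lambda_{25L}(Ly))]\le C\,\Pi .
\]

\emph{Case (ii).} Fix $v$, $k$ and a possible value $D$ of $D_v$ with $|D|=k$. Write $\Delta=\Delta_{z,k}$, and split $\Piv(\Delta)$ into the events $\mathcal E_A=\{K'=A,\ K\cap\Delta\ne\emptyset\}$ as before. Let $D(A)$ be the deterministic set of sites of $D\setminus\{v\}$ which are not near $A$. If $\mathcal E_A$, (ii) and $\{D_v=D\}$ all occur, then $|D(A)|\ge k/3-1$ and $D(A)\subset\Bad$.

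The event $\mathcal E_A$ is determined by the $X_Q$ for cells which meet $A$ or are not contained in $\Delta$. For $(y,0)\in D(A)$, the box $\Lambda_{25L}(Ly)$ is contained in $\Delta$ and avoids $A$. So none of these cells has an edge in $\Lambda_{24L}(Ly)$, and Proposition \ref{prop:coding}(b) gives
\[
\Prb[\mathcal E_A,\ D(A)\subset\Bad]\le\varepsilon^{|D(A)|}\,\Prb[\mathcal E_A].
\]
Summing over the relevant $A$ and over $D$, and using \eqref{eq:J},
\[
\Prb[\mathcal J_v,\ |D_v|=k,\ \text{(ii)}]\le C_0^k\,\varepsilon^{k/3-1}\,\Prb[\Piv(\Delta_{z,k})].
\]

\emph{Case (iii).} The same bound follows by splitting $\Piv(\Delta)$ into the events $\{K=A,\ K'\cap\Delta\ne\emptyset\}$, with $A\subset\Lambda_{n-1}$ meeting $\Delta$. These are again determined by the cells which meet $A$ or are not contained in $\Delta$.

Finally, apply Lemma \ref{lem:bridge} with $\mu=1/(60L)$. A cell meets $\Delta_{z,k}$ for at most $Ck^d$ values of $z$, and $j\le30k$. The total contribution of cases (ii) and (iii) is thus at most
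\[
C\sum_{k\ge1}k^{d+1}\big(eC_0\varepsilon^{1/3}\big)^k\,\Pi\le C\,\Pi .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:flow}}
We use the following form of the OSSS inequality \cite{OSSS}; see \cite{DRTV} for countable products. If an algorithm almost surely determines a $\{0,1\}$-valued function $f$ of independent variables in finitely many steps, and reads $Z_v$ with probability $\delta_v$, then
\[
\operatorname{Var}(f)\le\sum_v\delta_v\Inf_v .
\]
No monotonicity of $f$ is required.

For $1\le k\le n$, consider the following algorithm. Compute $\eta^s$ on the edges touching each block $B_y$ that meets $\partial\Lambda_k$. Then keep doing so for each block containing a vertex of $\Lambda_n$ that has been found to be connected to $\partial\Lambda_k$. This determines $f$.

The variable $Z_v$ is read only if $v$ is linked to some $(y,0)$ such that a vertex $u\in B_y\cap\Lambda_n$ is connected to $\partial\Lambda_k$. By Proposition \ref{prop:coding}(b) with $E=\emptyset$ and the choice of $\varepsilon$, the link has probability at most $Ce^{-c|v-(y,0)|}$. The Cauchy--Schwarz inequality gives
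\[
\delta_v^{(k)}\le C\sum_y\sum_{u\in B_y\cap\Lambda_n}e^{-c|v-(y,0)|}\sqrt{\theta_{|k-|u||}},
\qquad\text{so}\qquad
\frac1n\sum_{k=1}^n\delta_v^{(k)}\le\frac Cn\sum_{k=0}^{n-1}\sqrt{\theta_k}.
\]
Average the OSSS inequality over $k$, and use Proposition \ref{prop:influence} and Lemma \ref{lem:surgery}. On $[\frac14,\frac34]$, we obtain
\begin{equation}\label{eq:diff}
\theta_n(1-\theta_n)\le C\Big(\frac1n\sum_{k=0}^{n-1}\sqrt{\theta_k}\Big)\theta_n' .
\end{equation}

We claim that there is a constant $t_*$ such that, for $t\ge t_*$, $n\ge t^3$ and $\frac14\le s\le\frac34-\frac1t$,
\begin{equation}\label{eq:step}
\theta_n(s)\ge e^{-t}\quad\Longrightarrow\quad\theta_{\lceil n/t^3\rceil}(s+1/t)\ge t^{-6}.
\end{equation}
Suppose that the conclusion fails. By monotonicity in both arguments, on $[s,s+1/t]$ we have $\theta_n\le\frac12$, and the average in \eqref{eq:diff} is at most $3t^{-3}$. Hence $(\log\theta_n)'\ge ct^3$ on this interval. Integrating gives $ct^2\le t$, which is false for large $t$.

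Increase $t_*$ so that $t_*\ge4$ and $6\log t\le\sqrt t$ for $t\ge t_*$. For large $n$, put $t_0=(d+1)\log n$, so that $\theta_n(\frac14)\ge e^{-t_0}$ by Lemma \ref{lem:poly}. Define $t_{i+1}=6\log t_i$, and stop at the first $J$ with $t_J<t_*$. Since $t_{i+1}\le\sqrt{t_i}\le t_i/2$ for $i<J$,
\[
\sum_{i<J}\frac1{t_i}\le\frac2{t_*}\le\frac12,\qquad\prod_{i<J}t_i^3\le t_0^6 .
\]
We may therefore apply \eqref{eq:step} $J$ times. This gives $\theta_m(\frac34)\ge e^{-t_*}$ for some $m\ge n/t_0^6$. Letting $n\to\infty$ and using $\theta_m(1)\ge\theta_m(\frac34)$, we conclude that
\[
\ell[0\cc\infty]\ge e^{-t_*}>0 .
\]

Proposition \ref{prop:mixing} gives the statement about $G_n$. It also shows that $\ell$ is ergodic, so the number of infinite clusters is almost surely constant. Uniqueness now follows as in \cite{BK}. By Lemma \ref{lem:fill}, whatever the configuration on the other cells, all cells meeting a given box are full with positive probability. This excludes a finite number of infinite clusters larger than one. If there were infinitely many, it would produce a cluster with at least three ends, which is impossible for a translation-invariant percolation on $\Z^d$. \qed

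\begin{remark}\label{rem:complement}
If $q=2$, the constant chain $\mathbf 1$ is a flow, and the proof applies unchanged to the complement $\eta+\mathbf 1$. Indeed, we used only symmetry, Propositions \ref{prop:mixing} and \ref{prop:coding}, the lower bound on conditional probabilities within a cell, and invariance of the law under adding $\gamma(\omega)$. Each of these passes from $\eta$ to $\eta+\mathbf 1$.
\end{remark}

\section{Edge weights $x\ge1$}\label{sec:large}
\subsection{The case $q\ge3$}
Here a local estimate suffices.

\begin{proposition}\label{prop:large}
For $d\ge2$, $q\ge3$ and $x\ge1$, every Gibbs measure of the $q$-flow model on $\Z^d$ almost surely has an infinite cluster.
\end{proposition}

\begin{proof}
Let $P$ be a unit square containing an edge $e$, and condition on $\eta$ outside $P$. There are $q$ completions. One with $k$ closed edges has relative weight $x^{-k}$, and each edge of $P$ is closed in exactly one completion. The completion with $\eta_e=0$ has weight at most $x^{-1}$. The others, of which there are at least two, have at most three closed edges in total. So one of them has weight at least $x^{-1}$, and another has weight at least $x^{-3}$. Thus
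\begin{equation}\label{eq:plaq}
\Prb[\eta_e=0\mid\eta\text{ outside }P]\le\frac1{2+x^{-2}}<\frac12 .
\end{equation}

If $d\ge3$, each edge of a fixed coordinate plane lies in a square with no other edge in that plane. By \eqref{eq:plaq}, the open edges of the plane dominate Bernoulli percolation with parameter larger than $\frac12$, which percolates \cite{Gri}.

If $d=2$, the flow is the gradient of a $\Z/q\Z$-valued height function on the faces. Normalize it to vanish at a given face, and explore the cluster of faces of height zero containing that face, one face at a time. The heights already revealed are functions of $\eta$ outside the next face. By \eqref{eq:plaq}, the cluster is dominated by that of site percolation with parameter less than $\frac12$, whose radius has exponential tails \cite{Gri}. Hence the probability that a dual circuit crossing only closed edges surrounds $\Lambda_N$ tends to zero as $N\to\infty$.
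\end{proof}

\subsection{Proof of Theorem \ref{thm:ising}}
Let $q=2$. For $x\le1$, (C2), \eqref{eq:current} and the inequality $1-\sqrt{1-x^2}\le x$ give the stochastic dominations $\ell_x\preceq\mathbf P^\emptyset_\beta\preceq\phi$. The last measure does not percolate for $\beta\le\beta_c$ \cite{ADS}. It remains to show that $\ell_x$ percolates for all $x>x_c$.

Let $d\ge3$. Theorem \ref{thm:flow} covers $x_c<x<1$, and Remark \ref{rem:complement} covers $1<x<1/x_c$. The case $x=1$ is proved in \cite{HKK}. If $x\ge1/x_c$, put $t=1/x$. Since $x_c$ is at most its planar value, $t\le\sqrt2-1$. The measure $\ell_t$ is dominated by the random-cluster measure with $p=2t/(1+t)\le2-\sqrt2$, and hence by $\Prb_{2-\sqrt2}$. So $\ell_x$ dominates $\Prb_{\sqrt2-1}$. This is supercritical: the quotient of $\Z^3$ by $(1,1,1)\Z$ is the triangular lattice, so the bond percolation threshold of $\Z^3$ is at most $2\sin(\pi/18)<\sqrt2-1$ \cite{BS,Gri}.

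Let $d=2$. By \cite[Theorem 1.3]{GMM}, only $x=1+\sqrt2$ remains. Put $t=1/x$ and let $\eta\sim\ell_t$. For a finite edge set $F$,
\begin{equation}\label{eq:peierls}
\ell_t[F\subset\eta]\le t^{|F|}\,\ell_t[F\cap\eta=\emptyset]\le t^{|F|}(1-c)^{|F|/4}.
\end{equation}
For the first inequality, note that on a finite graph $G$ the high-temperature expansion identifies the ratio of the two probabilities as $t^{|F|}\langle\sigma_{\partial F}\rangle_{G\setminus F}$, and the Ising correlation is at most $1$. For the second, at least $|F|/4$ cells contain an edge of $F$. Given the other cells, such an edge is open with probability at least $c$.

Suppose that $\Lambda_N$, $N\ge1$, is not connected to infinity in the complement of $\eta$. Take a shortest dual circuit which surrounds $\Lambda_N$ and crosses only edges of $\eta$. It cannot follow three sides of a dual face in succession. If it did, the vertex at the centre of that face would lie outside $\Lambda_N$, and its fourth edge would belong to $\eta$ by parity, giving a shorter circuit.

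So the circuit never turns the same way at two consecutive steps. Distinguishing straight steps from turns gives the transfer matrix $\left(\begin{smallmatrix}1&2\\1&1\end{smallmatrix}\right)$, whose largest eigenvalue is $1+\sqrt2=1/t$. There are therefore at most $Ckt^{-k}$ such circuits of length $k$. By \eqref{eq:peierls},
\[
\ell_x[\Lambda_N\not\cc\infty]\le\sum_{k\ge N}Ck(1-c)^{k/4}<1
\]
for large $N$. Translation invariance finishes the proof. \qed

\section{Open questions}\label{sec:open}
For $q\ge3$ and $d\ge3$, Theorem \ref{thm:flow} reduces percolation to two conjectures on the random-cluster model. It would be preferable to avoid them.

\begin{question}
Can one prove that $\ell^q_x$ percolates for all $x\in(x_c,1)$ without (S) and (M)?
\end{question}

This is of interest even for $q=2$. The motivation in \cite{DC16} was to deduce exponential decay of truncated correlations from percolation of the single current. Our proof uses the estimate of \cite{DGR} as an input, so it does not give an independent proof of that decay.

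\begin{question}
Does the radius of a finite cluster of $\ell_x$ have exponential tails for every $x>x_c$ and $d\geq3$?
\end{question}

\appendix
\section{Proofs of the mixing estimates}\label{app:mixing}
We use the domain Markov property, the FKG inequality and the comparison between boundary conditions. Together they have the following consequence. Under $\phi^0_{\Lambda_N}[\,\cdot\mid\mathcal F]$ with $\mathcal F$ increasing, and given the states of any edges outside a subgraph $G$, the configuration in $G$ dominates $\phi^0_G$.

\subsection{Proof of Proposition \ref{prop:unique}}
Let $d\ge3$ and $w=2L_0+1$. We use the slab argument of \cite{Pis}. For $k>w$, any two vertices of the shell $\Lambda_k\setminus\Lambda_{k-w}$ are joined by a sequence of boundedly many intersecting isometric copies of $S_k$ inside the shell. By (S) and FKG, they are connected with probability at least some $\delta>0$ under the free measure on the shell, uniformly in $k$.

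Fix $y,z\in\partial\Lambda_n$. Let $\mathcal E_k$ be the event that, using only edges of $E(\Lambda_n)\setminus E(\Lambda_k)$, both are connected to $\partial\Lambda_k$ but not to each other. Then $\mathcal E_{k-w}\subset\mathcal E_k$. Given the edges outside $\Lambda_k$, and on $\mathcal E_k$, the next shell joins the two clusters with probability at least $\delta$. So $\mathcal E_m$ has probability at most $Ce^{-c(n-m)}$. A union bound over $y,z$ proves the first estimate.

For the second, take $cn$ disjoint parallel slabs centred at points of $\Lambda_n$. Each connects its centre to any prescribed distance with conditional probability at least $\delta$.

Let $d=2$. The dual model is subcritical \cite{BD}, so its one-arm probability decays exponentially even with wired boundary conditions \cite{DRT}. Hence, with probability at least $1-Cne^{-c(n-m)}$, an open circuit in $\Lambda_n$ surrounds $\Lambda_m$. This event is increasing and implies $\U(m,n)$, which gives the first estimate. The second follows by bounding the probability of a dual circuit around $\Lambda_n$. Conditioning on the outermost open circuit also gives $\phi^0_{\Lambda_n}[\omega_e]\ge(1-Ce^{-cn})\phi^1_{\Lambda_n}[\omega_e]$, so (M) holds in the plane. \qed

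\subsection{Proof of Proposition \ref{prop:mixing}}
We may assume $m\ge4$. Put $N=n+m$, $n_1=n+\lfloor m/4\rfloor$ and $n_2=n+\lfloor m/2\rfloor$. Consider \eqref{eq:coupling} on $\Lambda_N$ with sources $a$ on $\partial\Lambda_N$.

The event $\mathcal F_a$ depends only on which vertices of $\partial\Lambda_N$ are connected to each other. On $\U(n_2,N)$, this is not affected by the edges of $\Lambda_{n_2}$. Thus, on this event and given the edges outside $\Lambda_{n_2}$, the configuration inside is an unconditioned random-cluster configuration with some boundary condition. Now use Proposition \ref{prop:unique}, condition (M), an increasing coupling and a union bound over edges. They show that the law of $\omega|_{\Lambda_{n_1}}$ is within $N^{2d}\negl(m)$ of its law under $\phi$. Also, $\U(n,n_1)$ fails with probability at most $N^{2d}\negl(m)$.

Suppose that $\U(n,n_1)$ occurs, and let $\alpha=\eta|_{\Lambda_n}$. Consider the clusters of $\omega$ restricted to $E(\Lambda_{n_1})\setminus E(\Lambda_n)$, including isolated vertices. The divergence $\partial\alpha$ sums to zero on each cluster that misses $\Lambda_n$ or $\partial\Lambda_{n_1}$. Its total sum is zero, so the same holds for the remaining cluster, if there is one. Hence $\alpha$ extends to a flow on $\omega\cap\Lambda_{n_1}$.

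The law of $\alpha$ given $\omega$ is invariant under adding restrictions of such flows. It is therefore uniform on the group of these restrictions, which depends only on $\omega|_{\Lambda_{n_1}}$. We conclude that the law of $\alpha$ is within $N^{2d}\negl(m)$ of a law that does not depend on $a$. Since $\ell$ is Gibbs, its marginal on $\Lambda_N$ is a mixture over $a$, and the proposition follows. \qed

\section{Construction of the coding}\label{app:coding}
In this appendix we prove Proposition \ref{prop:coding}. An edge \emph{belongs} to the block $B_y=Ly+\{0,\dots,L-1\}^d$ containing its lower endpoint.

\subsection{Glauber dynamics}
Each edge rings at the times of an independent rate-one Poisson process on $\mathbb R$, and each ring carries an independent uniform mark $U\in[0,1]$. At a ring, the edge $e$ is set open if $U\le\pi_e(\omega)$ and closed otherwise. Here $\pi_e(\omega)=p$ if the endpoints of $e$ are connected in $\omega\setminus\{e\}$, and $\pi_e(\omega)=x$ otherwise. In a box with free or wired boundary, this dynamics is monotone, and reversible for the corresponding random-cluster measure.

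Let $(\omega^N_t)_{t\in\mathbb R}$ be the stationary free dynamics in $\Lambda_N$, constructed by coupling from the past. It increases with $N$ to a process $(\omega_t)$ with $\omega_t\sim\phi$. The limit obeys the same update rule, since connections use finite paths.

The \emph{extremal pair} in a box consists of the free dynamics started from the empty configuration and the wired dynamics started from the all-open one. By monotonicity, it encloses $\omega_t$, and also any extremal pair started earlier in a larger box. Let $\rho(n)$ be the probability that the extremal pair in $\Lambda_n$ disagrees at a given edge at the origin after time $n$. This is non-increasing in $n$. The following argument is that of Martinelli and Olivieri \cite{MO}, as extended in \cite{HaS}.

\begin{lemma}\label{lem:MO}
We have $\rho(n)=\negl(n)$.
\end{lemma}

\begin{proof}
Let $\psi(m)$ be the difference in (M). Convergence to equilibrium in $\Lambda_m$ gives $\limsup_n\rho(n)\le\psi(m)$, so $\rho(n)\to0$. We claim that for $m\le n$,
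\[
\rho(2n)\le Cm^d\rho(n)^2+\psi(m).
\]
Run the extremal pair in $\Lambda_{2n}$ from time $0$. At time $n$, it disagrees somewhere in $\Lambda_m$ with probability at most $Cm^d\rho(n)$. Given this, it disagrees at the central edge at time $2n$ with probability at most $\rho(n)$.

Otherwise, both processes equal $\omega_n$ on $\Lambda_m$ at time $n$. Afterwards they are enclosed by the free and wired dynamics in $\Lambda_m$ started from $\omega_n|_{\Lambda_m}$. The law of this initial state lies between $\phi^0_{\Lambda_m}$ and $\phi^1_{\Lambda_m}$. By monotonicity, these two dynamics disagree at the central edge with probability at most $\psi(m)$. This proves the claim.

Taking $m=\min(n,\lceil\rho(n)^{-1/(2d)}\rceil)$ and using (M) gives $\rho(2n)\le C\rho(n)^{3/2}+\negl(n)$. For every $A>0$ and all large $n$, it follows that $(2n)^A\rho(2n)\le\frac12n^A\rho(n)+1$. Hence $n^A\rho(n)$ is bounded.
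\end{proof}

To pass from fixed times to intervals, let $\mathcal E$ be an event depending on the states of $k$ edges in these processes. After $\mathcal E$ first occurs, none of the $k$ edges rings for a time $1/k$ with probability $1/e$. Thus
\begin{equation}\label{eq:interval}
\Prb[\mathcal E\text{ occurs at some time in }[t_1,t_2]]\le3k\int_{t_1}^{t_2+1}\Prb[\mathcal E\text{ occurs at time }t]\,dt .
\end{equation}

\subsection{Local generation of flows}
Given $\mathcal B\subset\Z^d$, define a \emph{region} $\mathcal N(y)$ for each $y\in\Z^d$. If $y\notin\mathcal B$, it is the box $\Lambda_{5L}(Ly)$. If $y\in\mathcal B$, it is the connected component of the graph $\bigcup_{z\in\mathcal B}\Lambda_{5L}(Lz)$ containing $\Lambda_{5L}(Ly)$.

\begin{lemma}\label{lem:cycles}
Suppose that every $y\notin\mathcal B$ is $L$-regular for $\omega$. Then every finitely supported flow on $\omega$ is a finite sum of finitely supported flows on $\omega$, each lying in one region.
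\end{lemma}

\begin{proof}
We identify walks with chains. It suffices to treat a cycle $\gamma=(v_0,\dots,v_k=v_0)$. Let $v_i\in B_{y_i}$. We may assume that $\gamma$ lies in none of the boxes $\Lambda_{4L}(Ly_i)$. If $y_i\notin\mathcal B$, there is then an open path $g_i$ from $v_i$ to the hub $h_{y_i}$ inside $\Lambda_{4L}(Ly_i)$.

For neighbours $y,z\notin\mathcal B$, choose an open path $\lambda(y,z)=-\lambda(z,y)$ from $h_y$ to $h_z$ inside $\Lambda_{4L}(Ly)\cup\Lambda_{4L}(Lz)$. Set $\lambda(y,z)=0$ if $y=z$ or if one of them is in $\mathcal B$, and extend $\lambda$ linearly. The closed walk $(y_i)$ in $\Z^d$ is a finite linear combination $\sum_Pn_P\,\partial P$ of boundaries of unit squares.

Call step $i$ \emph{clean} if $y_i,y_{i+1}\notin\mathcal B$. Subtract from $\gamma$ the following flows on $\omega$, each of which lies in one box $\Lambda_{5L}(Ly)$:
\begin{itemize}
\item $(v_i,v_{i+1})+g_{i+1}-\lambda(y_i,y_{i+1})-g_i$, for each clean step $i$;
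\item $n_P\lambda(\partial P)$, for each square $P$ with no corner in $\mathcal B$.
\end{itemize}
The remainder is the flow
\[
\sum_{i\text{ not clean}}(v_i,v_{i+1})+\sum_{i\text{ clean}}(g_i-g_{i+1})+\sum_{P\text{ with a corner in }\mathcal B}n_P\lambda(\partial P).
\]
The middle sum telescopes, leaving only paths $g_i$ adjacent to steps that are not clean. So the remainder is supported in $\bigcup_{z\in\mathcal B}\Lambda_{5L}(Lz)$. Its restriction to each of its clusters is a flow lying in one region.
\end{proof}

\subsection{Proof of Proposition \ref{prop:coding}(a)}
Let $I_j=[-(j+1)L,-jL]$. The variable $Z_{(y,j)}$ consists of the rings and marks during $I_j$ of the edges belonging to $B_y$. For $j=0$, it also contains an independent uniform \emph{seed}.

Run the extremal pair in $\Lambda_{7L}(Ly)$ from time $-(j+2)L$. The site $(y,j)$ is \emph{good} if, at all times in $I_j$,
\begin{itemize}
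\item the pair agrees on $\Lambda_{5L}(Ly)$, where it then equals $\omega_t$, and
\item $y$ is $L$-regular for this configuration, and remains so after changing any one edge.
\end{itemize}
Otherwise it is \emph{bad}. The status of a site depends only on variables within distance $7$. By Lemma \ref{lem:MO}, Proposition \ref{prop:unique}, the finite energy of $\phi$ and \eqref{eq:interval}, a site is bad with probability $\negl(L)$. For large $L$, a Peierls argument shows that almost surely every site is linked to only finitely many sites.

Let $\mathcal B_j=\{y:(y,j)\in\Bad\}$, and let $\mathcal N_j(y)$ be the corresponding regions, which are finite. Use the seed at $(y,0)$ to sample a uniform flow $\eta_y$ on $\omega_0\cap\mathcal N_0(y)$, and set $\eta=\sum_y\eta_y$. This sum is locally finite. A sum of independent uniform elements of subgroups of a finite abelian group is uniform on the subgroup they generate. So, by Lemma \ref{lem:cycles}, the law of $\eta$ given all rings and marks is the one in (C1), with $\omega=\omega_0$. In particular, $\eta\sim\ell$, and
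\begin{equation}\label{eq:indep}
\eta\text{ and }\Bad\text{ are conditionally independent given }\omega_0 .
\end{equation}

Fix $y$. Let $T$ consist of $(y,0)$ and the sites reached from it by steps of length at most $20$ landing on bad sites. Let $T^+$ be the set of sites within distance $20$ of $T$. The algorithm explores $T$ and reads all variables within distance $27$ of it. These sites are all linked to $(y,0)$. The variables read determine the status of each site of $T^+$, and the bad sites of $T^+$ belong to $T$.

We claim that, for each $(z,j)\in T^+$, they also determine $\omega_t$ for $t\in I_j$ on the edges belonging to $B_z$. This is clear for good sites. For bad sites, use downward induction on $j$. If $(z,j)\in T^+$ is bad, then $(z,j+1)\in T^+$, so the state at the start of $I_j$ is known. Now go in chronological order through the finitely many rings during $I_j$ in these bad blocks.

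At a ring of an edge $e$ belonging to $B_z$, we must decide whether $e$ lies on a cycle of $\omega_t\cup\{e\}$. Lemma \ref{lem:cycles} applies to this configuration with $\mathcal B=\mathcal B_j$. So it suffices to look for a cycle inside one of the regions containing $e$. These are $\mathcal N_j(z)$ and boxes $\Lambda_{5L}(Lz')$ with $|z'-z|\le6$. They are determined by the statuses in $T^+$, and their edges belong to blocks $B_{z''}$ with $(z'',j)\in T^+$. The current states of these edges are known, which proves the claim.

Likewise, every region $\mathcal N_0(z)$ meeting $\Lambda_{2L}(Ly)$ is determined, as are its seed and the restriction of $\omega_0$ to it. Hence $\eta$ is determined on $\Lambda_{2L}(Ly)$. \qed

\subsection{Proof of Proposition \ref{prop:coding}(b)}
The idea is to generate the past from $\omega_0$ by running the dynamics backwards. The reversed dynamics forgets its initial state, so only sites with $j=0$ can be much affected by conditioning.

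\emph{Step 1: time reversal.} Work first in $\Lambda_N$, with $N$ large. The trajectory $(\omega^N_t)$, together with its ring times, is reversible. Given the trajectory and the ring times, the marks are independent. Each is uniform on $[0,\pi_e]$ or on $(\pi_e,1]$, according to the outcome of its update.

We may therefore sample the past as follows. Take $\omega^N_0\sim\phi^0_{\Lambda_N}$, and run a dynamics $(\hat\omega_t)_{t\ge0}$ from it with fresh rings and marks. Reverse time to obtain the past trajectory and ring times. Then reconstruct the original marks, using one more fresh uniform variable per ring. All fresh variables are independent of $\omega^N_0$.

\emph{Step 2: localization.} For $v=(y,j)$, consider the free and wired dynamics in $\Lambda_{12L}(Ly)$ driven by the fresh variables. If $j\ge1$, start them at time $(j-1)L$ from the empty and all-open configurations, respectively. If $j=0$, start both at time $0$ from $\hat\omega_0$. In either case they enclose $\hat\omega_t$. Let $G_v$ be the event that, throughout $[jL,(j+2)L]$,
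\begin{itemize}
\item the two dynamics agree on $\Lambda_{10L}(Ly)$, and
\item their common value satisfies the translate of $\U(1,L)$ by each vertex of $\Lambda_{7L}(Ly)$.
\end{itemize}
By the second condition, on $G_v$ the value of $\pi_e$ for $e$ in $\Lambda_{7L}(Ly)$ can be read off from $\Lambda_{10L}(Ly)$. So all marks needed to decide the status of $v$ can be reconstructed from this local pair of dynamics and the extra uniform variables.

Let $H_v$ be the event that $G_v$ fails, or that $G_v$ holds and the locally reconstructed marks make $v$ bad. Then
\begin{equation}\label{eq:H}
\{v\in\Bad\}\subset H_v\subset\{v\in\Bad\}\cup G_v^c .
\end{equation}
The definition of $H_v$ does not involve $N$. It depends on the fresh variables in $\Lambda_{12L}(Ly)$ during $[\max(j-1,0)L,(j+2)L]$. It depends on the initial state only if $j=0$, and then only through $\Lambda_{12L}(Ly)$. Let $p_v(\omega)$ be its probability given the initial state $\omega$.

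For an initial state with law $\phi$, we have $\Prb[G_v^c]=\negl(L)$. For $j\ge1$, this follows from Lemma \ref{lem:MO}, Proposition \ref{prop:unique} and \eqref{eq:interval}. For $j=0$, realize the initial state as the state at time $0$ of a two-sided stationary dynamics. The extremal pair started at time $-L$ then encloses both local dynamics, and the same estimates apply. Letting $N\to\infty$ in \eqref{eq:H}, we get $\phi[p_v]=\negl(L)$, uniformly in $v$.

\emph{Step 3: conditioning on the flow.} Choose $D'\subset D$ with $|D'|\ge|D|/101^{d+1}$ and mutual distances larger than $50$. The events $H_v$, $v\in D'$, use disjoint fresh variables. By \eqref{eq:H}, for every non-negative local function $g$,
\[
\mathbb E\big[g(\omega^N_0)\,\mathbf 1[D\subset\Bad]\big]\le\mathbb E\Big[g(\omega^N_0)\prod_{v\in D'}p_v(\omega^N_0)\Big].
\]
Letting $N\to\infty$ gives $\Prb[D\subset\Bad\mid\omega_0]\le\prod_{v\in D'}p_v(\omega_0)$. The factors depend on disjoint edge sets. So, by \eqref{eq:indep} and (C2),
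\[
\Prb[D\subset\Bad\mid\eta]\le\prod_{v\in D'}\bar p_v(\eta),\qquad\text{where }\bar p_v(\eta)=\mathbb E[p_v(\omega_0)\mid\eta].
\]

For $j\ge1$, the factor $\bar p_v$ is a constant of size $\negl(L)$. For $v=(y,0)$, it is a $[0,1]$-valued function of $\eta|_{\Lambda_{12L}(Ly)}$ with mean $\negl(L)$. By Proposition \ref{prop:mixing}, its conditional mean given $\eta$ outside $\Lambda_{24L}(Ly)$ is also $\negl(L)$, uniformly in the conditioning. These boxes are disjoint and contain no edge of $E$. Integrating them out one at a time gives
\[
\Prb\big[D\subset\Bad\ \big|\ \eta|_E\big]\le\negl(L)^{|D'|}\le\varepsilon^{|D|}
\]
once $L$ is large enough. \qed

\end{document}
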